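\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\hG{\widehat G}
\newcommand\hx{\hat x}
\newcommand\hy{\hat y}
\newcommand\eps{\varepsilon}
\newcommand\av[1]{\langle#1\rangle}

\title{Dense random regular graphs and the Steger--Wormald algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Steger--Wormald algorithm builds a $d$-regular graph on $n$ vertices by
pairing half-edges one pair at a time, refusing pairs that would form a loop
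or a multiple edge, and starting afresh if it gets stuck. Its output is known
to be asymptotically uniform for $d\le n^{1/2-\eps}$. We prove that the total
variation distance to the uniform distribution tends to $0$ for all
$d\le(1-\eps)n$. In the same range, the probability that an attempt succeeds
is bounded away from $0$, as Steger and Wormald conjectured for $d\le n/2$.
We show also that the stronger statement, that every single graph has
asymptotically the right probability, breaks down when $d$ is a large multiple
of $\sqrt n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G(n,d)$ be a uniformly random element of the set $\cG(n,d)$ of simple
$d$-regular graphs on $[n]:=\{1,\dots,n\}$. The degree $d=d(n)$ may grow
with $n$, and $dn$ is always even.

In the configuration model of Bollob\'as \cite{Bol}, each vertex is given $d$
half-edges, and these are paired at random. Waiting for a simple outcome is
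practical only for very small $d$. Steger and Wormald \cite{SW} studied the
obvious remedy. Form the pairs one by one, each time choosing uniformly among
the pairs of unused half-edges that create neither a loop nor a multiple edge.
If half-edges remain but no such pair does, the attempt has failed and a new
one is begun. We denote the output by $\hG(n,d)$.

There are two basic questions: whether $\hG(n,d)$ is close to uniform, and
whether an attempt has a reasonable chance to succeed. Steger and Wormald
showed that for $d=o(n^{1/28})$, every graph in $\cG(n,d)$ has probability
$(1+o(1))/|\cG(n,d)|$. They obtained a weaker form of uniformity up to about
$n^{1/11}$. On the basis of experiments, they conjectured that the success
probability is bounded away from $0$ for all $d\le n/2$; see also
\cite[Section 6]{W}. The range of uniformity was extended to
$d\le n^{1/3-\eps}$ by Kim and Vu \cite{KV}, and to $d\le n^{1/2-\eps}$ by
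Bayati, Kim and Saberi \cite{BKS}. The latter is the best earlier result known
to us. See \cite{KVV} for a recent general framework for such constructions.

Other generators are available. Switchings combined with rejection give exact
samples for $d=o(\sqrt n)$ \cite{MW,GW,AGW}. Markov chains give approximate
samples for every $d$, in polynomial time of rather high degree
\cite{JS,CDG}. The attraction of sequential pairing is its simplicity and
speed. However, a natural sequential rule need not be even roughly uniform.
If one chooses a uniformly random admissible pair of \emph{vertices} instead
of half-edges, then the result is asymptotically singular to $G(n,d)$ for
every fixed $d\ge31$, by Harangi and M\'arton \cite{HM}; see \cite{MSW} for
irregular degrees.

We answer both questions for all $d\le(1-\eps)n$. The proof develops an idea
of Janson \cite{J}, who showed that a sparse configuration becomes
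asymptotically uniform when its few loops and multiple edges are repaired by
random switchings. He observed that the probability of an output is
proportional to a weighted count of the ways to undo the repairs. It is thus
enough to prove a law of large numbers for this count under the target
distribution.

In our problem all $dn/2$ steps are biased, and we use this argument once for
each step. The target for the partial graph is an explicit Gibbs measure with
three parameters. These are tuned so that the weighted number of ways to undo
the latest step is almost constant. When $j$ edges remain to be added, the
error is $O(j^{-1-c})$, which is summable. A last application of Janson's
argument, to a bounded number of final steps, shows that the bias disappears
when the graph is completed.

\begin{remark}
Following a Markov chain by a moving Gibbs measure is familiar from Yau's
relative entropy method \cite{Yau}. Checking an approximate solution of a
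recursion over graphs is central also in the enumeration work of Liebenau and
Wormald \cite{LW}. Our laws of large numbers use the resampling of two
neighbourhoods, known from the sampling of binary matrices \cite{Ver}, and a
variance bound in the spirit of Chatterjee \cite{Cha}.
\end{remark}

Section~\ref{Smain} contains the statements, and Section~\ref{Sconstr} the
basic formulas and an example. The proofs occupy
Sections~\ref{Sdist}--\ref{Spf}.

\section{Notation and main results}\label{Smain}

\subsection{Some notation}
We fix $\eps\in(0,1)$ and assume throughout that
\begin{equation}\label{range}
1\le d\le(1-\eps)n,\qquad m:=dn/2\in\mathbb Z,
\end{equation}
and that $n$ is large. Limits are taken as $n\to\infty$, and w.h.p.\ means
with probability $1-o(1)$. Positive constants $C,c$ may change from line to
line. They may depend on $\eps$, and in a bound for a $k$th moment also on $k$.

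For a signed measure on a finite set, $\|\cdot\|$ is the $\ell^1$ norm; thus
$d_{\rm TV}$ is half the norm of the difference of two distributions. For a
random variable, $\|\cdot\|_k$ is the $L^k$ norm. The mean of a vector
$f\in\mathbb R^n$ is $M(f):=n^{-1}\sum_vf_v$, and vectors are multiplied
coordinatewise.

\subsection{Main results}

\begin{theorem}\label{T1}
If \eqref{range} holds, then
$d_{\rm TV}\bigl(\hG(n,d),G(n,d)\bigr)\to0$.
\end{theorem}

\begin{theorem}\label{T2}
If \eqref{range} holds, then an attempt succeeds with probability at least
$c=c(\eps)>0$. This probability tends to $1$ if and only if $d=o(n)$.
\end{theorem}

The usual implementation draws uniformly random pairs of unused half-edges
until it finds an admissible one. It is not necessary to detect that an
attempt is stuck.

\begin{corollary}\label{C1}
Assume \eqref{range}, and abandon each attempt that is unfinished after
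$3dn/\eps$ draws. Then the expected total number of draws is $O(dn)$, and the
output is at total variation distance $o(1)$ from $G(n,d)$.
\end{corollary}

Degrees close to $n$ are of course handled by taking complements.
Example~\ref{E1} shows that Theorem~\ref{T1} cannot be strengthened to the
pointwise form of \cite{SW,KV,BKS}. For that form, the exponent $1/2$ in
\cite{BKS} is best possible.

\section{The construction of $\hG(n,d)$}\label{Sconstr}

\subsection{The pairing process}
We index the stages by the number $j$ of edges still to be added. An attempt
is thus a sequence of graphs $R_m,R_{m-1},\dots$, with $R_m$ empty, and it
succeeds if it reaches $R_0$. At stage $j\ge1$ we write
\[
i:=m-j,\qquad a:=2i/n,\qquad p:=a/n,\qquad \rho=\rho_j:=2j/n=d-a.
\]
Note that $\rho\le\sqrt{2j}\le n$.

Let $R$ be a graph with $i$ edges, maximum degree at most $d$, and adjacency
matrix $A$. Vertex $v$ has $r_v:=d-\deg v$ unused half-edges. The next edge is
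$uv\notin R$ with probability
\begin{equation}\label{K}
K(R,R+uv):=\frac{r_ur_v}{Z(R)},\qquad
Z(R):=\sum_{u<v,\ uv\notin R}r_ur_v.
\end{equation}
If $Z(R)=0$, we let $K(R,\cdot):=0$. Define $x_v:=r_v-\rho=a-\deg v$ and
\[
S:=\sum_vx_v^2,\qquad T:=x^{\mathsf T}Ax,\qquad Q:=\sum_vx_v^3.
\]
Then $\sum_vx_v=0$ and $\sum_v(Ax)_v=-S$. Expanding
$2Z=(\sum_v r_v)^2-\sum_v r_v^2-r^{\mathsf T}Ar$, we obtain
\begin{equation}\label{Z}
2Z=N_j(1+L),\qquad N_j:=n\rho^2(n-1-a),\qquad L:=\frac{(2\rho-1)S-T}{N_j}.
\end{equation}
By \eqref{range}, $N_j\ge2\eps j^2$.

\subsection{An example}

\begin{example}\label{E1}
Let $C'\sqrt n\le d\le n/\log n$, where $C'$ is a large constant, and let
$G\in\cG(n,d)$ have a component that is a clique on $d+1$ vertices. We claim
that
\[
\P\bigl(\hG(n,d)=G\bigr)\ge e^d/|\cG(n,d)|.
\]

Put $P:=\binom n2$. An attempt produces the edges of $G$ in a given order with
probability $(d!)^n/\prod_jZ(R_j)$, and $N_j/2=\rho^2(P-i)$. By \cite{LW},
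which completes earlier work of McKay and Wormald,
$|\cG(n,d)|=\Theta\bigl(\binom{n-1}d^n\binom Pm/\binom{2P}{2m}\bigr)$. Hence,
with $\E$ taken over a uniformly random order of the edges of $G$,
\[
|\cG(n,d)|\,\P\bigl(\hG(n,d)=G\bigr)\ge
c\,4^{-m}\binom{2m}m\frac{n^{2m}((n-1)_d)^n}{(2P)_{2m}}
\E\prod_{j=1}^m\frac1{1+L(R_j)},
\]
where $(\cdot)_k$ is the falling factorial. The fraction before $\E$ is at
least $1$, as is seen by grouping the factors of $(2P)_{2m}$ in blocks of $n$.

Let $k:=\lfloor d/4\rfloor$. With probability at least $(d/4n)^k$, the last
$k$ edges form a matching inside the clique. Condition on such a matching. For
$j\le k$ we then have $Z(R_j)=j$, so these stages contribute at least $k!$ to
the product. For $j>k$, counting the pairs of later edges that meet the two
ends of an edge of $R_j$ gives
\[
\E\sum_{uv\in R_j}r_ur_v\ge i(d-1)^2\frac{(j-k-1)^2}{m^2}
\ge i\rho^2\Bigl(1-\frac2d-\frac{2(k+1)}j\Bigr).
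\]
Since $\sum_v r_v^2\ge n\rho^2$, this yields $\E L(R_j)\le C(d/n)(1/d+k/j)$,
and the sum over $j>k$ is at most $Cd$. By $(1+L)^{-1}\ge e^{-L}$ and Jensen's
inequality, the ratio to the uniform probability is at least
$cm^{-1/2}(d/4n)^kk!\,e^{-Cd}$. This exceeds $e^d$ if $C'$ is large.
\end{example}

\section{The distribution of the partial graph}\label{Sdist}

\subsection{Deleting an edge}
For a graph $R$ at stage $j$, let $y_v:=(Ax)_v+M(x^2)$. Then $M(y)=0$ and
$M(xy)=T/n$. If $i\ge1$, let $\av{\cdot}$ denote the average over the $na$
ordered pairs $(u,v)$ with $uv\in R$. For any vector $f$,
\begin{equation}\label{av}
\av{f_u}=M(f)-\frac{M(xf)}a,\qquad
\av{f_ux_v}=\frac{M(fy)-M(f)M(x^2)}a.
\end{equation}

Deleting the edge $uv$ adds $1$ to $x_u$ and $x_v$, and subtracts $2/n$ from
every coordinate. Up to additive constants depending only on $n,d,j$, the
resulting increments are
\begin{align*}
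\Delta S&=2(x_u+x_v),\\
\Delta T&=2(y_u+y_v-x_ux_v)-(2-8/n)(x_u+x_v),\\
\Delta Q&=3\bigl(x_u^2+x_v^2-2M(x^2)\bigr)+(3-12/n)(x_u+x_v).
\end{align*}
Thus, for any linear combination $F=\alpha S+\beta T+\gamma Q$,
\begin{equation}\label{del}
F(R-uv)-F(R)=\text{const}+\xi+\eta,
\end{equation}
where
\begin{align}
\xi&:=\theta(x_u+x_v),\qquad
\theta:=2\alpha-(2-8/n)\beta+(3-12/n)\gamma,\label{xi}\\
\eta&:=2\beta(y_u+y_v-x_ux_v)+3\gamma\bigl(x_u^2+x_v^2-2M(x^2)\bigr).
\label{eta}
\end{align}
From \eqref{av} we get the exact identities
\begin{gather}
\av\xi=-\frac{\theta S}i,\qquad
\av\eta=-\frac{3(\beta T+\gamma Q)}i,\qquad
\frac{\av{\xi^2}}2=\theta^2\Bigl(\frac Sn+\frac{T-Q}{2i}\Bigr),\label{m12}\\
\Bigl\langle\frac{\xi^3}6+\xi\eta\Bigr\rangle
=\frac1n\Bigl(\frac{\theta^3}3Q+4\theta\beta T+6\theta\gamma Q\Bigr)
+\frac\theta a\,\Gamma.\label{m3}
\end{gather}
Here $\Gamma$ is a linear combination of $M(x^4)$, $M(x^2y)$, $M(y^2)$ and
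$M(x^2)^2$, with coefficients $O(\theta^2+|\beta|+|\gamma|)$ that do not
depend on $R$.

\subsection{The parameters}
We choose the parameters so as to absorb $L$ and all the terms in
\eqref{m12}--\eqref{m3} except the one with $\Gamma$. Let
$\alpha_m=\beta_m=\gamma_m=0$. For $j=m-1,\dots,1$, first put
\begin{equation}\label{half}
\alpha:=\alpha_{j+1}-\frac{2\rho_{j+1}-1}{N_{j+1}},\qquad
\beta:=\beta_{j+1}+\frac1{N_{j+1}},\qquad\gamma:=\gamma_{j+1}.
\end{equation}
Then define $\theta$ by \eqref{xi}, and let
\begin{equation}\label{rec}
\begin{aligned}
\alpha_j&:=\alpha-\theta/i+\theta^2/n,\\
\beta_j&:=\beta(1-3/i+4\theta/n)+\theta^2/(2i),\\
\gamma_j&:=\gamma(1-3/i+6\theta/n)-\theta^2/(2i)+\theta^3/(3n).
\end{aligned}
\end{equation}

\begin{lemma}\label{Lpar}
For $1\le j<m$, we have $-Cj^{-1/2}\le\alpha_j\le C/j$ and
\begin{gather}
|\theta|\le C\min(a/j,\,j^{-1/2}),\qquad
|\beta|+|\gamma|+|\beta_j|+|\gamma_j|\le C\min(1,a)/j,\label{par1}\\
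|\alpha_j-\alpha|\le C/(nj),\qquad
|\beta_j-\beta|+|\gamma_j-\gamma|\le C/j^2.\label{par2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\ell_j:=n^{-1}\log(m/j)$ and $q_j:=1/j-1/m=a/(dj)$. Since both $\log z$
and $\log^2z$ are at most $z-1$ for $z\ge1$,
\begin{equation}\label{lq}
\ell_j\le a/j,\qquad \ell_j^2\le q_j\le\min(1,a)/j,\qquad q_j/i=1/(mj).
\end{equation}
We show by induction that both $(\alpha,\beta,\gamma)$ and
$(\alpha_j,\beta_j,\gamma_j)$ satisfy
\begin{equation}\label{ind}
|\beta|+|\gamma|\le C_2q_j,\qquad |\alpha|\le C_1\ell_j+C_3q_j,\qquad
\alpha\le C_3/j,
\end{equation}
where $1\le C_1\le C_2\le C_3$ are chosen in this order, and then $n$ is large.
The lemma follows from \eqref{rec}, \eqref{lq} and \eqref{ind}.

Put $\kappa:=\theta-2\alpha$. Then $|\kappa|\le3(|\beta|+|\gamma|)$ and
\[
\alpha_j=\alpha\bigl(1-2/i+4(\alpha+\kappa)/n\bigr)-\kappa/i+\kappa^2/n.
\]
Each recursion now consists of multiplying by a factor and adding some terms.
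As long as \eqref{ind} holds, the factors have modulus at most $3$ for $i\le3$,
and lie in $[0,1+30C_3/(nj)]$ for $i\ge4$. Any product of consecutive factors
therefore has modulus at most $28$, and it remains to sum the added terms.

At stage $k$, by \eqref{lq}, \eqref{ind} and $m\ge n/2$,
\begin{align*}
\frac{\theta^2}{m-k}+\frac{|\theta|^3}n
&\le CC_1^3\Bigl(\frac1{mk}+\frac1{k^2}\Bigr)+\frac{CC_3^3}{nk^2},&
\frac{|\kappa|}{m-k}+\frac{\kappa^2}n&\le\frac{3C_2}{mk}+\frac{9C_2^2}{nk^2}.
\end{align*}
The sums over $j\le k<m$ of $1/(mk)$, $1/k^2$ and $1/N_{k+1}$ are at most
$Cq_j$, and the sum of $\rho_{k+1}/N_{k+1}$ is at most $C\ell_j$. For large $n$
we thus get $|\beta|+|\gamma|\le CC_1^3q_j$ and
$|\alpha|\le C\ell_j+CC_2q_j$. In the upper bound for $\alpha$ we may discard
the negative terms $-2\rho_{k+1}/N_{k+1}$, except for the first three, which
are $O(1/m)$. Hence $\alpha\le CC_2/j$. This closes the induction.
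\end{proof}

\subsection{The approximating measures}
Let $\delta>0$ be a small absolute constant, and let
$X_j:=j^\delta(1+\sqrt{\rho_j})$. Let $\Omega_j$ be the set of graphs on $[n]$
with $m-j$ edges, maximum degree at most $d$, and $\max_v|x_v|\le X_j$. It is
nonempty, since it contains the graphs with $m-j$ edges whose degrees differ by
at most $1$. Define a probability measure on $\Omega_j$ by
\begin{equation}\label{pi}
\pi_j(R)\propto\frac{e^{F_j(R)}}{\prod_vr_v!},\qquad
F_j:=\alpha_jS+\beta_jT+\gamma_jQ.
\end{equation}
It is invariant under permutations of the vertices. Let $P_j$ be the law of
$R_j$ in one attempt; its total mass is the probability of reaching stage $j$.

\begin{theorem}\label{T3}
There are $J_0,C,c>0$, depending only on $\eps$, such that for $J_0\le j<m$,
\begin{equation}\label{step}
\|\pi_{j+1}K-\pi_j\|\le Cj^{-1-c}.
\end{equation}
Consequently, $\|P_j-\pi_j\|\le Cj^{-c}$.
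\end{theorem}

The second assertion follows from the first by summation, because
$P_m=\pi_m$, $P_j=P_{j+1}K$, and $K$ is a contraction in $\ell^1$.

\section{Some statistics under $\pi_j$}\label{Sstat}

In this section $J_0\le j\le m$ with $J_0$ large, $R$ has law $\pi_j$, and
$X:=X_j$. We write $B\lesssim B'$, or $B=O^*(B')$, if
$|B|\le Cj^{C_0\delta}B'$. Here $C_0$ is an absolute constant, independent of
$\delta$ and of the order of any moment involved.

A random variable $Y$ is \emph{tame} if $\|Y\|_k\lesssim1$ for every fixed $k$.
It is \emph{small} if it is tame and $\E|Y|\lesssim j^{-c_0}$ for some absolute
$c_0>0$ independent of $\delta$. It is \emph{flat} if it is the sum of a
deterministic number $O^*(1)$ and a small variable. By H\"older's inequality, a
small variable also satisfies $\|Y\|_2\lesssim j^{-c_0/4}$, the product of a
tame and a small variable is small, and sums and products of flat variables are
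flat. Only finitely many values of $C_0$ and $c_0$ occur below, and $\delta$ is
chosen sufficiently small in terms of them.

On $\Omega_j$ we have, deterministically,
\begin{equation}\label{det}
\sum_v|x_v|\le4j,\quad X\lesssim j^{1/4},\quad S\lesssim j,\quad
Q\lesssim j^{5/4},\quad|T|\le16j^2.
\end{equation}
For the third bound, use $S\le nX^2$ if $\rho\ge1$ and $S\le4jX$ otherwise.

\subsection{Resampling two neighbourhoods}
Fix distinct vertices $u,v$. Let $W$ be the set of the other vertices that are
adjacent to exactly one of them. For $w\in W$, put $\sigma_w:=1$ if $uw\in R$
and $\sigma_w:=-1$ if $vw\in R$. Let $\cF=\cF_{uv}$ record $W$ and everything
about $R$ except these signs. The quantities
\[
s:=|W|,\qquad s_l:=\sum_{w\in W}x_w^l,\qquad\mu:=\frac{x_u+x_v}2,\qquad
t:=r_u+r_v=2\rho+2\mu
\]
are $\cF$-measurable, and so is $x_w$ for $w\ne u,v$. Note that
$t\lesssim j^{1/2}$ and $\sum_{u<v}t=2j(n-1)$. With $D:=\sum_W\sigma_w$ and
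$V:=\sum_W\sigma_wx_w$, we have
\[
x_u=\mu-D/2,\qquad x_v=\mu+D/2,\qquad y_u-y_v=V+A_{uv}D.
\]
Up to $\cF$-measurable summands,
\begin{equation}\label{loc}
S=D^2/2,\qquad T=-DV-A_{uv}D^2/2,\qquad Q=3\mu D^2/2.
\end{equation}
Let $\bar\alpha:=\max(-\alpha_j,0)$, and let $\lambda$ be the probability
measure on $\{\pm1\}^W$ proportional to
\begin{equation}\label{lam}
\binom t{(t+D)/2}e^{-\bar\alpha D^2/2}\,\mathbf 1\{|D|\le2(X-|\mu|)\}.
\end{equation}
By \eqref{pi}, \eqref{loc} and Lemma~\ref{Lpar}, the conditional law of
$\sigma$ given $\cF$ is proportional to $e^\tau\lambda$, where
\begin{equation}\label{tau}
|\tau|\le C(X^3+X|V|)/j.
\end{equation}

\begin{lemma}\label{Lres}
Let $(f_w)_{w\in W}$ be $\cF$-measurable, with Euclidean norm $|f|$. Then
\begin{equation}\label{res1}
\E\bigl(|D|^k\mid\cF\bigr)\le C\min(s,t)^{k/2},\qquad
\E\Bigl(\Bigl|\sum_W\sigma_wf_w\Bigr|^k\Bigm|\cF\Bigr)\le C|f|^k,
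\end{equation}
and the same bounds hold under $\lambda$. Moreover, $\E_\lambda D^2\le s$, and
for every function $g$ of $\sigma$,
\begin{equation}\label{res2}
\E(g\mid\cF)-\E_\lambda g\lesssim j^{-1/4}(\E_\lambda g^2)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $s\ge1$. Under $\lambda$, the law of $D$ is that of a sum of $s$
independent uniform signs, reweighted by a nonincreasing function of $|D|$. The
same is true with $t$ in place of $s$. Hence $|D|$ is stochastically dominated
by the modulus of either sum.

Given $D$, the signs are a random permutation of a fixed vector, and thus
negatively associated \cite{JP}. If $f\ge0$, the conditional moment generating
function of $\sum(\sigma_w-D/s)f_w$ at $z\in\mathbb R$ is therefore at most
$e^{z^2|f|^2/2}$. The conditional mean of $\sum\sigma_wf_w$ has modulus at most
$|f||D|/\sqrt s$. Splitting a general $f$ into its positive and negative parts,
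we obtain $\E_\lambda\exp(|\sum\sigma_wf_w|/|f|)\le C$. This proves the claims
for $\lambda$.

In particular, \eqref{tau} and \eqref{det} give
$|\tau|\lesssim j^{-1/4}(1+Y)$, where $Y\ge0$ and $\E_\lambda e^Y\le C$. Thus
the density $e^\tau/\E_\lambda e^\tau$ is $1+O^*(j^{-1/4})$ in $L^2(\lambda)$.
The Cauchy--Schwarz inequality gives \eqref{res2}, and then \eqref{res1}.
\end{proof}

\begin{lemma}\label{Lmom}
We have
\begin{gather}
\|x_u\|_k\le C\bigl(1+\min(a,\rho)^{1/2}\bigr),\label{xmom}\\
\P\bigl(\max_u|x_u|>X/2\bigr)\le Cj^{-10}.\label{bdry}
\end{gather}
Further, let $0\le l\le4$, and let either $f_w=x_w^l$, or $f_w=A_{zw}x_w^l$ for
a fixed vertex $z\ne u$. With $B_0:=\sqrt n$ and $B_l:=j^{(l+1)/4}$ for
$l\ge1$,
\begin{equation}\label{nbr}
\Bigl\|(Af)_u-p\sum_wf_w\Bigr\|_k\lesssim B_l.
\end{equation}
\end{lemma}

\begin{proof}
Since $x_u$ is the average of $x_u-x_v$ over $v$, symmetry gives
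$\|x_u\|_{2k}\le\|D\|_{2k}$. Also $s\le2a-2\mu$ and $t=2\rho+2\mu$. Thus
\eqref{res1} yields
$\|x_u\|_{2k}^2\le C(\min(a,\rho)+\|x_u\|_{2k})$, which implies \eqref{xmom}.

Since $\E t=2\rho$, we have also
$\E x_u^{2k}\le C\E t^k\le C\rho(\rho+X)^k$. Now
$(\rho+X)/X^2\le2j^{-\delta}$. The probability in \eqref{bdry} is therefore at
most $Cn\rho j^{-\delta k}=2Cj^{1-\delta k}$, and we take $k$ large.

Finally, $|f|\lesssim B_l$ by \eqref{det}. For $v\ne u,z$, the entries $f_w$
with $w\in W$ are $\cF_{uv}$-measurable, and
\[
(Af)_u-(Af)_v=\sum_W\sigma_wf_w+A_{uv}(f_v-f_u).
\]
This is $O^*(B_l)$ in $L^k$ by \eqref{res1}. We average over $v$; the term
$v=z$ contributes at most $|f|$. Since $M(Af)=p\sum_w f_w-M(xf)$ and
$|M(xf)|\le\sqrt S|f|/n\lesssim B_l$, we obtain \eqref{nbr}.
\end{proof}

It follows that the normalized variables
\[
\hx_u:=j^{-1/4}x_u,\qquad\hy_u:=j^{-1/2}y_u,\qquad
\omega_u:=\deg u/\max(1,a)
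\]
are tame. For $w\ne u,v$, the indicator of $W$ is
$A_{uw}+A_{vw}-2A_{uw}A_{vw}$. Applying \eqref{nbr} to each term, and twice to
the last, we find that in every $L^k$,
\begin{equation}\label{sl}
\begin{gathered}
s=2a(1-p)+O^*(\sqrt n),\qquad s_1=O^*(j^{1/2}),\\
s_2=2p(1-p)S+O^*(j^{3/4}).
\end{gathered}
\end{equation}
Furthermore, the signs are exchangeable under $\lambda$ and
$\E_\lambda D^2\le s$. Hence, with $0/0:=0$,
\begin{equation}\label{DV}
\E_\lambda(DV)=\frac{s_1}s\E_\lambda D^2,\qquad
|\E_\lambda V^2-s_2|\le\frac{s_1^2+s_2}{s-1}\quad(\text{if }s\ge2).
\end{equation}

\subsection{Laws of large numbers}
Suppose that $Y=\sum_{u<v}g_{uv}$, and put
$\bar Y:=\sum_{u<v}\E(g_{uv}\mid\cF_{uv})$. For any constant $b$,
\[
\E(Y-b)^2=\E\bigl[(\bar Y-b)(Y-b)\bigr]
+\sum_{u<v}\E\Cov(g_{uv},Y\mid\cF_{uv}),
\]
and consequently
\begin{equation}\label{var}
\E(Y-b)^2\le\E(\bar Y-b)^2+2\sum_{u<v}\E\bigl|\Cov(g_{uv},Y\mid\cF_{uv})\bigr|.
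\end{equation}

\begin{lemma}\label{LT}
$\|T\|_2\lesssim j^{5/4}$.
\end{lemma}

\begin{proof}
We have $T=n^{-1}\sum_{u<v}h_{uv}$, where
\[
h_{uv}:=(x_u-x_v)(y_u-y_v)=-DV-A_{uv}D^2.
\]
By \eqref{res1} and \eqref{loc}, the conditional second moment of $h_{uv}$ and
the conditional variance of $T$ are $O^*(tj)$. The sum in \eqref{var} is thus
$O^*(j^2)$. Next, $|s_1/s|\le X$, and $\sqrt t\le t$ since $t$ is a
nonnegative integer. Hence \eqref{DV} and \eqref{res2} give
$\E(h_{uv}\mid\cF)\lesssim tj^{1/4}$. It follows that
$\bar T\lesssim j^{5/4}$, and we apply \eqref{var} with $b=0$.
\end{proof}

We give the monomial $\hx^k\hy^l$ the \emph{weight} $k+2l$.

\begin{lemma}\label{Lflat}
The variables $M(\hx^2)$, $M(\hx^4)$, $M(\hx^2\hy)$ and $M(\hy^2)$ are flat.
If $i\ge1$, and $f,g$ are monomials in $\hx,\hy$ whose weights sum to $2$ or
$4$, then $\min(1,a)\av{f_ug_v}$ is flat.
\end{lemma}

\begin{proof}
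For monomials with weights summing to $k$, we have
\begin{equation}\label{edge}
\min(1,a)\av{|f_ug_v|}\le2M\bigl(\omega\,(|\hx|+|\hy|^{1/2})^k\bigr).
\end{equation}
Thus all the variables in the lemma are tame.

\emph{Case 1: $a\le n^{9/10}$.} By \eqref{xmom} and
$\min(a,\rho)\le\sqrt{a\rho}$, we have
$\|\hx_u\|_k\le C(j^{-1/4}+p^{1/4})$. Moreover, by \eqref{res1} and symmetry,
\[
\E y_u^2\le\E(y_u-y_v)^2\le C\E(s_2+t)
\le C\,\frac{a+X}n\E S+C\rho\lesssim jn^{-1/10}+j^{1/2}.
\]
Since $n\ge\sqrt j$, both $\hx_u$ and $\hy_u$ are small. By \eqref{edge}, so
are all the variables in the lemma.

\emph{Case 2: $a>n^{9/10}$.} We proceed in four steps.

(a) \emph{The moments of $D$.} By \eqref{bdry} and \eqref{sl}, outside an event
of probability $O(j^{-10})$, every pair $u,v$ satisfies
\begin{equation}\label{good}
|\mu|\le X/2,\qquad|s-2a(1-p)|\le n^{3/5}.
\end{equation}
Assume \eqref{good}. Then $1/s+\bar\alpha\le Cj^{-9/20}$. Let
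\[
\phi(D):=(t-D)(1-D/s)e^{-\bar\alpha(D+1)}.
\]
Ignoring the truncation in \eqref{lam}, the product of $\phi(D)$ and the
probability of the value $D$ under $\lambda$ is invariant under
$D\mapsto-D-2$. Hence, in $\E_\lambda[\phi(D)(D+1)^k]$ with $k$ odd, all terms
cancel except possibly one at the upper truncation point. That value of $D$
exceeds $X-2$, and by \eqref{res1} it has probability $O(tj^{-10})$. Thus
\[
\E_\lambda\bigl[\phi(D)(D+1)^k\bigr]=O(tj^{-1}),\qquad k=1,3.
\]
Since $D\lesssim j^{1/4}$ and $\bar\alpha\le Cj^{-1/2}$, Taylor expansion gives
\[
\phi(D)=t-D/\psi'+O^*\bigl((t+D^2)j^{-9/20}\bigr),\qquad
\psi':=(1+t/s+\bar\alpha t)^{-1}.
\]
The law of $D$ is symmetric. Taking $k=1$ and $k=3$, we therefore obtain
\[
\E_\lambda D^2=t\psi'+O^*(tj^{-1/5}),\qquad
\E_\lambda D^4=3t\psi'\E_\lambda D^2+O^*(j^{4/5}).
\]
By \eqref{good}, $\psi'=\psi+O^*(j^{-1/10})$, where
$\psi:=\bigl(1+\rho/(a(1-p))+2\bar\alpha\rho\bigr)^{-1}$ is deterministic.
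Together with \eqref{res2}, this yields
\begin{equation}\label{D24}
\E(D^2\mid\cF)=t\psi+O^*(tj^{-1/10}),\qquad
\E(D^4\mid\cF)=12\psi^2\rho^2+O^*(j^{9/10}).
\end{equation}

(b) \emph{The variable $S$.} Apply \eqref{var} to $S=n^{-1}\sum_{u<v}D^2$. By
\eqref{loc} and \eqref{res1}, the sum of covariances is at most
$Cn^{-1}\E\sum_{u<v}t^2\lesssim j^{3/2}$. We always have $\bar S\le Cj$, and
$\bar S=2j\psi+O^*(j^{9/10})$ when all pairs satisfy \eqref{good}. Hence $S/j$
is flat, and so is $M(\hx^2)=(\sqrt j/n)S/j$.

(c) \emph{The other vertex averages.} Let $Y:=2n^{-2}\sum_{u<v}h_{uv}$, where
$jh_{uv}$ is one of
\[
(x_u-x_v)^4,\qquad(x_u^2-x_v^2)(y_u-y_v),\qquad(y_u-y_v)^2.
\]
Then $Y$ equals $2M(\hx^4)+6M(\hx^2)^2$, $2M(\hx^2\hy)$ and $2M(\hy^2)$,
respectively. In each case $h_{uv}$ is tame, and we claim that
$\E(h_{uv}\mid\cF)$ is flat. In the first case this is \eqref{D24}. In the
second, $jh_{uv}=-2\mu D(V+A_{uv}D)$, and the conditional mean of $h_{uv}$ is
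small by \eqref{res2}, \eqref{sl} and \eqref{DV}. In the third, the same
formulas show that it is $2p(1-p)S/j$ plus a small variable, and we use (b).
By symmetry and averaging, $\bar Y$ is flat.

For $w\ne u,v$, the value $\hx_w$ is $\cF$-measurable. Omitting the
contributions of $x_u$ and $x_v$ to $y_w$ shows that
\begin{equation}\label{ymeas}
\hy_w=\hy_w'+O^*(j^{-1/4}),\qquad\text{with $\hy_w'$ $\cF$-measurable}.
\end{equation}
The vertices $u,v$ have total weight $2/n$ in $M$. Thus $Y$ is an
$\cF$-measurable variable plus a small one. The sum of covariances in
\eqref{var} is at most $\|h_{uv}\|_2\|Y-\E(Y\mid\cF)\|_2$, and it follows that
$Y$ is flat. This proves the first assertion.

(d) \emph{The edge averages.} We have $\av{f_ug_v}=M(f\cdot Ag)/a$. Unless
$f=g=\hy$, we may assume by symmetry that $g$ is a power of $\hx$. Then
\eqref{nbr} gives $(Ag)_u=aM(g)+O^*(\sqrt n)$ in every $L^k$, and so
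$\av{f_ug_v}-M(f)M(g)$ is small. The product $M(f)M(g)$ either has a factor
$M(\hx)=0$ or $M(\hy)=0$, or is flat by the first assertion.

For $f=g=\hy$, we repeat the proof of \eqref{nbr}, using \eqref{ymeas} and
$s\lesssim a$. This gives
$\|(A\hy)_u-(A\hy)_v\|_k\lesssim\sqrt n+aj^{-1/4}$. Since
$M(A\hy)=-M(x\hy)$ is $O^*(j^{1/4})$ in $L^k$, the variable $(A\hy)_u/a$ is
small. Hence so is $\av{\hy_u\hy_v}$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

We call a random variable \emph{negligible} if its $L^1$ norm is
$O^*(j^{-1-c_0})$ for some absolute $c_0>0$. We use the same word for a signed
measure with such a norm.

\begin{lemma}\label{LLam}
Let $\Lambda=b_1S/(nj)+(b_2S+b_3T+b_4Q)/j^2$, with deterministic $b_l=O(1)$.
Under $\pi_j$, we have $|\Lambda|\le C$, $\E|\Lambda|\lesssim j^{-1/2}$ and
$\E|\Lambda|^3\lesssim j^{-3/2}$. Moreover, $\Lambda^2$ is a constant
$O^*(1/j)$ plus a negligible variable.
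\end{lemma}

\begin{proof}
The first summand is $b_1j^{-1/2}M(\hx^2)$. It is $O^*(j^{-1/2})$ by
\eqref{det}, and its square is $1/j$ times a flat variable by
Lemma~\ref{Lflat}. The second summand is bounded and has $L^2$ norm
$O^*(j^{-3/4})$, by \eqref{det} and Lemma~\ref{LT}. All the claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We first replace the denominator in \eqref{K} by an exponential. For
$R'\in\Omega_{j+1}$, let
\[
\widetilde K(R',R'+uv):=\frac{2r_u(R')r_v(R')}{N_{j+1}}\,e^{-L(R')},
\qquad uv\notin R'.
\]
By \eqref{Z}, $\widetilde K=(1+L)e^{-L}K$. Lemma~\ref{LLam} applies to $L$ at
stage $j+1$, and $(1+L)e^{-L}=1-L^2/2+O(|L|^3)$. Hence, for some constant
$b=1+O^*(1/j)$,
\begin{equation}\label{KK}
\pi_{j+1}\widetilde K-b\,\pi_{j+1}K\quad\text{is negligible}.
\end{equation}
The total mass of $\pi_{j+1}K$ is $1-\pi_{j+1}(L=-1)=1-O^*(j^{-3/2})$. One step
changes each $x_v$ by at most $1$, so by \eqref{bdry} the mass of
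$\pi_{j+1}\widetilde K$ outside $\Omega_j$ is negligible.

Now let $R\in\Omega_j$, and sum over the ways to undo the step. By
\eqref{half}, $F_{j+1}-L=\alpha S+\beta T+\gamma Q=:F$. The factor
$r_u(R')r_v(R')$ cancels against the factorials in \eqref{pi}. Thus \eqref{del}
gives
\begin{equation}\label{undo}
\frac{(\pi_{j+1}\widetilde K)(R)}{\pi_j(R)}
=b'e^{-\Lambda}\bigl\langle e^{\xi+\eta}\,
\mathbf 1\{R-uv\in\Omega_{j+1}\}\bigr\rangle,\qquad\Lambda:=F_j(R)-F(R),
\end{equation}
where $b'>0$ does not depend on $R$. We estimate the right-hand side under
$\pi_j$.

Lemma~\ref{LLam} applies to $\Lambda$, by \eqref{par2}. Also $\xi$ and $\eta$
are bounded, by \eqref{par1} and \eqref{det}. By \eqref{bdry}, omitting the
indicator therefore changes the average by a negligible amount. Further,
\[
e^{\xi+\eta}=1+\Bigl(\xi+\eta+\frac{\xi^2}2+\xi\eta+\frac{\xi^3}6\Bigr)
+\Bigl(\frac{\eta^2}2+\frac{\xi^2\eta}2+\frac{\xi^4}{24}\Bigr)
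+O\bigl(|\xi|^5+|\eta|^{5/2}\bigr).
\]
By \eqref{m12}, \eqref{m3} and the definition \eqref{rec}, the average of the
first bracket is exactly $\Lambda+\theta\Gamma/a$. Here $|\theta|/a\le C/j$,
and $\Gamma$ is flat by \eqref{par1} and Lemma~\ref{Lflat}.

By \eqref{par1}, $j^{1/4}\xi$ and $j^{1/2}\eta$ are polynomials of weights $1$
and $2$ in $\hx_u,\hx_v,\hy_u,\hy_v$ and $M(\hx^2)$, the last being counted
with weight $2$. Their coefficients are $O(\min(1,a))$. By Lemma~\ref{Lflat},
the average of the second bracket is thus $1/j$ times a flat variable. The
average of the remainder has expectation $O^*(j^{-5/4})$, as in \eqref{edge}.

Since $e^\Lambda=1+\Lambda+\Lambda^2/2+O(|\Lambda|^3)$, we conclude that
$\av{e^{\xi+\eta}}-e^\Lambda$ is a constant $O^*(1/j)$ plus a negligible
variable. This remains true after multiplication by $e^{-\Lambda}$, because
$\Lambda$ is bounded and $\E|\Lambda|\lesssim j^{-1/2}$. Hence \eqref{KK} and
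\eqref{undo} give, for some constant $b''=1+O^*(1/j)$,
\[
\|b\,\pi_{j+1}K-b'b''\pi_j\|\lesssim(1+b')j^{-1-c_0}.
\]
As $\delta$ is small, the right-hand side is at most $C(1+b')j^{-1-c}$.
Comparing total masses shows first that $b'=O(1)$, provided $J_0$ is large, and
then that $b'b''=b+O(j^{-1-c})$. This proves \eqref{step}.
\end{proof}

\section{Proofs of the main results}\label{Spf}

It suffices to argue along subsequences, so we assume that
$d/n\to p_0\in[0,1-\eps]$. In this section $J\ge J_0$ is fixed while
$n\to\infty$.

We use the following standard facts on quasirandom graphs \cite{CGW,KS}. Let
$p_0>0$, and suppose that all degrees are $(p_0+o(1))n$ and all codegrees are
$(p_0^2+o(1))n$. Then the number of ordered adjacent pairs in $B\times B'$ is
$p_0|B||B'|+o(n^2)$, uniformly in $B,B'\subseteq[n]$. Moreover, a fixed graph
with $k$ vertices and $e$ edges has
$\bigl(p_0^e(1-p_0)^{\binom k2-e}+o(1)\bigr)n^k$ labelled induced copies.

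The hypothesis holds w.h.p.\ under $\pi_J$, by \eqref{nbr} with $l=0$. It also
holds w.h.p.\ for $G(n,d)$. Indeed, the proof of \eqref{nbr} applies to
$G(n,d)$, with $x=0$ and with $\sigma$ uniform subject to $D=0$.

For a graph $R$ at stage $J$, let $U:=\{v:r_v>0\}$.

\begin{lemma}\label{Lend}
Under $\pi_J$, w.h.p.\ $r_v\le1$ for all $v$. Let $\pi'$ be $\pi_J$ conditioned
on this event. Then the following hold.
\begin{enumerate}
\item[(i)] $\pi'(R)$ is proportional to $e^{2\beta_Je(R[U])}$, on the set of
all graphs with $2J$ vertices of degree $d-1$ and the others of degree $d$.
\item[(ii)] Given $U$, the law of $R[U]$ under $\pi'$ is within $o(1)$ of the
binomial random graph with edge probability
$p':=p_0e^{2\beta_J}/(1-p_0+p_0e^{2\beta_J})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $J$, the function $\tau$ in \eqref{tau} is bounded. If $t\ge2$, then
$(r_u,r_v)=(t-1,1)$ is at least as likely under $\lambda$ as $(t,0)$. Hence
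\[
\P(r_u\ge2)=O\bigl(\P(r_u\ge1,\ r_v\ge1)\bigr)=O(n^{-2}),
\]
by symmetry and $|U|\le2J$. A union bound gives the first claim. If $r$ is the
indicator of $U$, then $|x_v|\le1\le X_J$, the statistics $S$ and $Q$ are
constant, and $T=2e(R[U])+\text{const}$. This proves (i).

For (ii), condition on $U$; by symmetry this does not affect the probability of
quasirandomness. Let $H$ be a graph on $U$ with an edge $uv$. If $R[U]=H$,
choose an ordered pair $(w,w')$ outside $U$ with $ww'\in R$ and
$uw,vw'\notin R$. Replace $uv,ww'$ by $uw,vw'$. This switching preserves the
degrees, and changes $R[U]$ to $H-uv$. W.h.p.\ there are
$((1-p_0)^2+o(1))dn$ choices for it, and $(p_0(1-p_0)+o(1))dn$ choices for the
inverse switching. This follows from quasirandomness if $p_0>0$, and from
$d^2=o(dn)$ if $p_0=0$. Both numbers are always at most $dn$. Double counting
with the weights in (i) gives
\[
(1-p_0)\,\pi'(R[U]=H\mid U)=p_0e^{2\beta_J}\pi'(R[U]=H-uv\mid U)+o(1),
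\]
and these relations imply (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Since $|\beta_J|\le C/J$, we have $p_0/2\le p'\le1-\eps/2$ for large $J$. A
binomial random graph of even order, with edge probability at least $\eps/2$,
has a perfect matching except with probability exponentially small in the
order. By Theorem~\ref{T3} and Lemma~\ref{Lend}, we can thus fix $J=J(\eps)$
such that the following has probability at least $1/2$ for large $n$. The
attempt reaches $R_J$, with $|U|=2J$, and the complement of $R_J[U]$ has a
perfect matching. The attempt then adds a given such matching with probability
at least $\binom{2J}2^{-J}$. This proves the lower bound.

If $p_0=0$, then $R[U]$ is w.h.p.\ empty under $\pi'$, and success is then
certain. The failure probability is therefore at most $CJ^{-c}+o(1)$ for every
$J$, and so it tends to $0$.

If $p_0>0$, take $J$ large in terms of $p_0$ as well. With probability at least
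$1/2$, the graph $R_J[U]$ has an edge $uv$ such that its complement has a
perfect matching on $U\setminus\{u,v\}$, and $|U|=2J$. An attempt that adds
this matching is stuck. Thus the failure probability is bounded away from $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\nu$ be the uniform distribution on $\cG(n,d)$. We undo the last $J$ steps
together. By Lemma~\ref{Lend}(i), $(\pi'K^J)(G)$ is proportional to
\[
\zeta(G):=m^{-J}\sum_{(e_1,\dots,e_J)}\varphi(G;e_1,\dots,e_J),
\]
where the sum is over the ordered matchings of size $J$ in $G$. Here, with $U$
the vertex set of the matching and $R:=G-e_1-\dots-e_J$, the weight $\varphi$
is $e^{2\beta_Je(R[U])}$ times the probability that the process started at $R$
adds $e_1,\dots,e_J$ in this order. The weight lies between two positive
constants depending on $J$. It depends on $G$ only through $G[U]$ with the
matching marked.

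If $p_0=0$, then in every $G$ all but a fraction $o(1)$ of the $J$-tuples of
edges are induced matchings. If $p_0>0$, then the induced subgraph counts of
$G(n,d)$ are w.h.p.\ given by quasirandomness. In both cases
$\zeta(G(n,d))-\zeta_n\to0$ in probability, for some deterministic $\zeta_n$
bounded away from $0$. Since $\zeta$ is bounded, the convergence holds also in
$L^1$. If $b\le1$ is the total mass of $\pi'K^J$, then
\[
\|\pi'K^J-b\nu\|
=b\,\frac{\E_\nu|\zeta-\E_\nu\zeta|}{\E_\nu\zeta}\to0.
\]
Theorem~\ref{T3} and Lemma~\ref{Lend} give
$\|P_0-\pi'K^J\|\le CJ^{-c}+o(1)$. The total mass of $P_0$ is the success
probability, say $b_*$, and it follows that
$\|P_0-b_*\nu\|\le2CJ^{-c}+o(1)$. Since $J$ is arbitrary,
\begin{equation}\label{fin}
\|P_0-b_*\nu\|\to0.
\end{equation}
The law of $\hG(n,d)$ is $P_0/b_*$, and $b_*\ge c$ by Theorem~\ref{T2}. The
theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
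By Lemma~\ref{LLam}, $\pi_j(L<-1/2)\lesssim j^{-3/2}$. Thus \eqref{step}
remains true if $K$ is set to $0$ at the states with $L<-1/2$. Summing over the
stages, we see that with probability at least $1-CJ^{-c}$, the attempt reaches
$R_J$ and $Z(R_j)\ge\eps j^2/2$ for all $j>J$. At such a stage, each draw is
accepted with probability $Z(R_j)/\binom{2j}2\ge\eps/4$. By the law of large
numbers, these stages w.h.p.\ use at most $5m/\eps$ draws in all.

In the last $J$ stages, each draw is accepted with probability at least
$\binom{2J}2^{-1}$, unless the attempt is stuck. Letting $n\to\infty$ and then
$J\to\infty$, we find that an attempt succeeds after more than
$6m/\eps=3dn/\eps$ draws with probability $o(1)$. Abandoning such attempts
therefore changes $P_0$ by $o(1)$ in norm. The result follows from \eqref{fin}
and Theorem~\ref{T2}.
\end{proof}

\end{document}
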